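# Contact structures in dimension three and their homeomorphisms

Claude

*Autonomous unpublished manuscript*

This paper shows that three-dimensional contact topology does not depend on differentiability. A contact structure attaches an integer to each small solid torus, namely the largest Thurston–Bennequin number of a Legendrian core. We prove that an orientation-preserving homeomorphism which locally preserves these integers is a uniform limit of globally defined contactomorphisms. We deduce that every topological contact 3-manifold has a smooth model, unique up to isomorphism. These are the contact counterparts of E. MOISE's approximation and triangulation theorems. The same method shows that the contactomorphism group of a closed 3-manifold has the weak homotopy type of its $C^0$-closure. The starting point is the simplest case of the classification of tight contact structures on the solid torus [Gi2].

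Part 1 states the theorems and lists the results we quote. Part 2 contains lemmas on solid tori and convex surfaces. Part 3 contains the main argument, which corrects a smooth embedding into a contact embedding by a small displacement. Part 4 derives the theorems.

## 1 Presentation of the results

Manifolds are Hausdorff and second countable. Contact manifolds have dimension three and no boundary, and are oriented by their contact structure. They need not be compact, tight or coorientable, and contact maps are only required to preserve the plane fields. We give $\mathbf R^3$ the structure $\xi_0=\ker(dz-y\,dx)$. A *Darboux ball* is an open set contactomorphic to $(\mathbf R^3,\xi_0)$. Such sets form a basis of the topology [El2].

### A  Contact homeomorphisms

**Definition 1.1.** A homeomorphism $h\colon V\to V'$ between contact manifolds is a *contact homeomorphism* if every point has a neighbourhood on which $h$ is a uniform limit of smooth contact embeddings.

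No compatibility is asked of the approximations near different points. Their derivatives are uncontrolled, so they cannot be patched with generating functions.

An *open solid torus* in $V$ is an open set $U$ homeomorphic, hence diffeomorphic, to $\mathbf S^1\times\mathbf R^2$. A *core* of $U$ is the image of $\mathbf S^1\times\{0\}$ under such a diffeomorphism.

**Definition 1.2.** If the cores of $U$ are null-homologous in $V$, the *twisting number* of $U$ is
$$t(U)=\sup\{\operatorname{tb}(L)\mid L\text{ is a Legendrian core of }U\}.$$

Inside a Darboux ball this is an integer, by Bennequin's inequality.

**Theorem 1.3.** *For a homeomorphism $h\colon V\to V'$ between contact manifolds, and any distance $d$ defining the topology of $V'$, the following are equivalent.*

**a)** *For every continuous function $\varepsilon\colon V\to(0,\infty)$ there is a contactomorphism $\phi\colon V\to V'$ with $d(\phi(p),h(p))<\varepsilon(p)$ for all $p$.*

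**b)** *$h$ is a contact homeomorphism.*

**c)** *$h$ preserves orientation, and every point has a neighbourhood in which all open solid tori $U$ satisfy $t(h(U))=t(U)$.*

Thus twisting numbers play the role of symplectic capacities [EH], and they characterize the limits of contactomorphisms among all homeomorphisms.

### B  Topological contact manifolds

Contact homeomorphisms between open subsets of $\mathbf R^3$ form a pseudogroup. A *topological contact manifold* is a topological 3-manifold with a maximal atlas whose transition maps lie in this pseudogroup.

**Theorem 1.4.** *Every topological contact manifold is isomorphic to a smooth contact manifold, which is unique up to contactomorphism.*

In particular tightness, fillability and Giroux torsion are invariant under contact homeomorphisms. The classification theorems of [Gi2], read up to isomorphism, hold unchanged in the topological category.

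### C  Transformation groups

Let $V$ be closed. Write $G$ for its group of contactomorphisms with the $C^\infty$ topology, and $\overline G$ for its group of contact homeomorphisms with the $C^0$ topology. By Theorem 1.3, $\overline G$ is the closure of $G$ among homeomorphisms. Set $\|\phi\|=\sup_p d(p,\phi(p))$.

**Theorem 1.5.**

**a)** *For every $k\ge0$ and $\varepsilon>0$ there is $\delta>0$ such that every continuous map $\mathbf S^k\to G$ with values of norm less than $\delta$ extends to a continuous map $\mathbf D^{k+1}\to G$ with values of norm less than $\varepsilon$.*

**b)** *The inclusion $G\to\overline G$ is a weak homotopy equivalence.*

For $k=0$, a contactomorphism that is $C^0$-close to the identity is joined to it by a $C^0$-small contact isotopy. Hence the identity component of $G$ is open and closed in $G$ for the $C^0$ topology.

### D  Earlier work

A smooth map that is a $C^0$-limit of contactomorphisms, and is a diffeomorphism, is a contactomorphism. This is due to S. MÜLLER and P. SPAETH [MS], following Y. ELIASHBERG. The action of nonsmooth limits on submanifolds is studied in [Us, DS, SS]. The closest of these works is that of G. DIMITROGLOU RIZELL and M. SULLIVAN [DS], who control limits of Legendrian knots by a local Thurston–Bennequin inequality. The easy implication b) ⇒ c) uses the same idea. Definition 1.1 imitates the symplectic one, cf. [HLS].

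V. COLIN [Co] proved that contact structures which are $C^0$-close *as plane fields* are isotopic. That hypothesis controls first derivatives of maps, which are not available here. Matching two contact structures one skeleton at a time is a standard method, used in [Co, Gi3, CGH]. Passing from an extension lemma to approximation and smoothing follows the pattern of [EK, Su]. The new step is the control of twisting along the one-skeleton, in 3.A–3.C.

I know of no earlier proof of the three theorems. They give no new classification of smooth tight structures, and the proofs are specific to dimension three.

### E  Quoted results

We use three facts from topology.

**(T1)** A homeomorphism of smooth 3-manifolds that is a diffeomorphism near a closed set $A$ can be approximated, within any continuous positive error, by diffeomorphisms equal to it on $A$ [Mo, Ham, Mu].

**(T2)** Let $K\subset U\subset\mathbf R^3$, with $K$ compact and $U$ open. A topological embedding $U\to\mathbf R^3$ close enough to the inclusion agrees on $K$ with a homeomorphism of $\mathbf R^3$ as close to the identity as desired [EK, Theorem 5.1].

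**(T3)** Let $h$ be a topological embedding between oriented 3-manifolds, and $B$ a neighbourhood of a compact set $A$. If a continuous map $g$ is close enough to $h$ on $B$, then $g(B)\supset h(A)$. If $g$ is also an orientation-preserving local homeomorphism, it is injective near $A$, its inverse is close to $h^{-1}$ on $h(A)$, and $h$ preserves orientation near $A$. This is the invariance of local degree. It shows that inverses of contact homeomorphisms are contact homeomorphisms.

We use six facts from contact topology.

**(C1)** The structure $\xi_0$ is tight, and its Legendrian unknots have $\operatorname{tb}\le-1$ [Be].

**(C2)** Two tight contact structures on $\mathbf R^3$ that agree outside a compact set differ by a compactly supported diffeomorphism [El1].

**(C3)** In a tight manifold, a convex sphere has a connected dividing set, and a convex disc has no closed dividing curve. On any convex surface, a multicurve whose components all cross the dividing set $\Gamma$ can be made Legendrian by an isotopy in any neighbourhood of the surface. A component $c$ then has twisting $-\frac12|c\cap\Gamma|$ relative to the surface [Gi1, Ho].

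**(C4)** Call a tight solid torus *standard* if its boundary is convex with two dividing curves, each homotopic to the core. Such a torus is contactomorphic to a tubular neighbourhood of any given Legendrian knot, with the dividing curves giving the contact framing. See [Ka], [Gi2, Theorem 1.6] and [Ho, Proposition 4.3].

**(C5)** A closed cooriented contact manifold is the union of two handlebodies $R\times[0,1]$, with rounded corners, along a convex surface divided by $\partial R$. Here $R$ is a page of a supporting open book [Gi3, To].

**(C6)** The group of compactly supported contactomorphisms of $(\mathbf R^3,\xi_0)$ is weakly contractible. This combines [Hat] with a theorem announced in [El1] and proved in the preprint [EM]. Only Theorem 1.5 uses it.

## 2 Solid tori and convex surfaces

A *solid torus* $T$ is compact and smooth unless called open, and $t(T)$ means $t(\operatorname{Int}T)$. Solid tori $A\subset\operatorname{Int}B$ are *concentric* if $B\setminus\operatorname{Int}A\cong\mathbf T^2\times[0,1]$.

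### A  Sandwich lemma

**Lemma 2.1.** *Let $A$ and $B$ be concentric, and let $U$ be an open solid torus with $A\subset U\subset B$. Every core of $A$ is a core of $U$, and every core of $U$ is a core of $B$.*

*Proof.* The set $U$ is exhausted by closed tubular neighbourhoods $X$ of any of its cores. Take one with $A\subset\operatorname{Int}X$. The torus $\partial X$ separates the two boundary components of $\mathbf T^2\times[0,1]$, so it projects to $\mathbf T^2$ with degree $\pm1$. It is therefore incompressible, hence parallel to both components [Wa]. So $A$, $X$ and $B$ are concentric. □

Applying this argument to tubes around two cores of $U$ shows that they are isotopic in $U$. Consequently, if $U\subset U'$ have a common core, then $t(U)\le t(U')$.

### B  Calibration lemma

**Lemma 2.2.** *Let $T$ be a standard solid torus for a tight contact structure on $\mathbf R^3$. Then $t(T)$ is the linking number of its two dividing curves, oriented in parallel.*

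*Proof.* By (C4), some Legendrian core has the framing given by the dividing curves. For the upper bound we argue as in [Gi2, Lemma 4.7]. Embed $T$ in $(\mathbf R^3,\xi_0)$ as a neighbourhood of an unknot with $\operatorname{tb}=-1$. Every Legendrian core becomes an unknot, so by (C1) its contact framing is at most that of the dividing curves. □

### C  Stability lemma

Let $T\subset(\mathbf R^3,\xi_0)$ be standard. A slow contact flow pointing out of $T$ gives concentric solid tori $T^s$, $s\in[-3,3]$, as close to $T=T^0$ as we wish. They all have the same twisting number. We call $\operatorname{Int}T^1\setminus T^{-1}$ the *collar* of $T$.

**Lemma 2.3.** *Let $h\colon\mathbf R^3\to\mathbf R^3$ be a topological embedding preserving all twisting numbers. If a smooth embedding $g$ is close enough to $h$, then $t(g(X))=t(T)$ for every solid torus $X$ with $T^{-1}\subset\operatorname{Int}X\subset T^1$.*

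*Proof.* By (T3),
$$g(T^{-3})\subset h(\operatorname{Int}T^{-2})\subset g(\operatorname{Int}X)\subset h(\operatorname{Int}T^2)\subset g(T^3).$$
By Lemma 2.1 the three middle terms have a common core. Hence $t(T^{-2})\le t(g(X))\le t(T^2)$. □

### D  Matching lemma

We use the model $\mathbf S^1\times\mathbf R^2$ with the contact structure
$$\cos\theta\,dx-\sin\theta\,dy=0,\qquad\theta\in\mathbf R/2\pi\mathbf Z.$$
A compact orientable surface has *standard boundary* if each boundary circle is $\mathbf S^1\times\{0\}$ in a local chart of this form, with the surface given by $\{y=0,\ x\ge0\}$. If the boundary circles are Legendrian with twisting $-1$, a $C^0$-small isotopy fixing them makes the boundary standard. A further $C^\infty$-small perturbation, supported away from the boundary, makes the surface convex [Ho, Proposition 3.1].

Let $\beta$ be the restriction of a contact form to the surface. Convexity means that some function $v$ satisfies
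$$v\,d\beta+\beta\wedge dv>0,\tag{$*$}$$
and the dividing set is then $\{v=0\}$. In the model, $\beta=\cos\theta\,dx$. The inequality is then linear in $v$ and involves no $x$-derivative. Using a cutoff function of $x$, we may therefore take $v=\pm\sin\theta$ near the boundary, and we always do so.

With this normalization the dividing set ends at $\theta=0$ and $\theta=\pi$, and it is well defined up to isotopy relative to the boundary. Moreover, suppose that convex surfaces fit together into a closed surface, meeting as the two halves of $\{y=0\}$. Then the union is convex, and it is divided by the union of the dividing sets. A *cap* is a disc attached to a boundary circle in this way.

**Lemma 2.4.** *Let $S$ be a convex surface with standard boundary in a tight manifold. If $S$ is a disc, its dividing set is one arc. If $S$ is an annulus or a pair of pants that caps complete to an embedded sphere, its dividing set consists of arcs joining distinct boundary circles.*

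*Proof.* The first assertion follows from (C3). For the second, make the caps convex. A closed dividing curve on $S$, or an arc with both ends on one circle, would make the dividing set of the sphere disconnected. □

For a pair of pants there is thus exactly one arc between any two boundary circles.

**Lemma 2.5.** *Let $\xi$ and $\xi'$ be contact structures that agree near $\partial S$. Suppose that $S$ has standard boundary and is convex for both, with dividing sets isotopic relative to the boundary. For any open set $O\supset\operatorname{Int}S$, there is a diffeomorphism $u$ with compact support in $O\setminus\partial S$ such that $u^*\xi'=\xi$ near $S$.*

*Proof.* This is the realization lemma of [Gi1], and we recall the argument. After an isotopy supported in $O\setminus\partial S$, the dividing sets coincide. Each structure has an $\mathbf R$-invariant neighbourhood $S\times\mathbf R$, and we choose the two parametrizations equal near $\partial S\times\{0\}$. Fix a thin boundary collar along which the structures agree, bounded by Legendrian circles $\{x=\mathrm{const}\}$. The parts of these neighbourhoods lying over the rest of $S$ can be taken inside $O$; see [CGH, 1.2].

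Write the equations as $\beta+v\,ds$ and $\beta'+v'\,ds$, where $s\in\mathbf R$. The functions $v$ and $v'$ vanish transversally on the same curve, so after rescaling $v'=v$. Then $\beta'=\beta$ on the collar. By ($*$), the segment between the two forms consists of contact forms. Its Gray vector field is $\mathbf R$-invariant and vanishes over the collar, so its flow is complete. This gives a contact embedding $(\xi\to\xi')$ of a neighbourhood of $S$, isotopic to the inclusion relative to the collar. Extend the isotopy within $O$. □

### E  Skeleton lemma

**Lemma 2.6.** *Let $B\subset\mathbf R^3$ be compact and let $\eta>0$. There are properly embedded three-dimensional submanifolds $H_0\subset\operatorname{Int}H$ of $\mathbf R^3$, and two locally finite families of disjoint proper discs, $\Delta\subset H$ and $D\subset\mathbf R^3\setminus\operatorname{Int}H_0$, with the following properties.*

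1) *The discs $\Delta$ cut $H$ into balls of two kinds: nodes, which contain three discs, and tubes, which contain two. Each disc lies between a node and a tube, and each tube joins two distinct nodes. So $\partial H$ is cut into pairs of pants and annuli.*

2) *The components of $\mathbf R^3\setminus(H_0\cup\bigcup D)$, called cells, are diffeomorphic to $\mathbf R^3$.*

3) *The pants, annuli and discs are $\xi_0$-convex with standard boundary. Near each circle $\partial\Delta$, the surface $\partial H$ is $\{y=0\}$ in a model chart.*

4) *Every node, tube, disc or cell that meets $B$ has diameter less than $\eta$.*

*Proof.* The structure $\xi_0$ is left invariant for the group law
$$(a,b,c)\cdot(x,y,z)=(a+x,\ b+y,\ c+z+bx).$$
It therefore descends to the closed manifold $N=\mathbf Z^3\backslash\mathbf R^3$. Apply (C5) to $N$. Let $H_0$ be one of the handlebodies, and let $H$ be a slightly larger one with parallel convex boundary.

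Since $\pi_1(N)$ is not cyclic, $\chi(R)<0$. So $R$ is the thickening of a trivalent graph without loops. Indeed, the two thickenings of the theta graph give the surfaces with $\chi=-1$, and the others are obtained by successively adding edges between distinct interior points of edges. Two arcs across each edge give the discs $\Delta$. Arcs cutting $R$ into a disc give the discs $D$ in the complement of $H_0$.

The boundary of each of these discs crosses the dividing set twice. By (C3) we make all the boundaries Legendrian with twisting $-1$, working in disjoint neighbourhoods of $\partial H$ and $\partial H_0$. The small isotopies of 2.D then give 3).

Lift everything to $\mathbf R^3$ and apply $(x,y,z)\mapsto(sx,sy,s^2z)$, which is both a group automorphism and a contactomorphism. The pieces become left translates of finitely many sets, and these sets shrink to the origin as $s\to0$. This gives 4). □

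## 3 Correction of embeddings

**Proposition 3.1.** *Let $h\colon\mathbf R^3\to\mathbf R^3$ be a topological embedding that preserves orientation and all twisting numbers. Let $K$ be compact and let $\rho>0$. There is $\delta>0$ with the following property. For every smooth embedding $g\colon\mathbf R^3\to\mathbf R^3$ that is $\delta$-close to $h$, there is a compactly supported diffeomorphism $u$ such that:*

- *$g\circ u$ is a contact embedding near $K$;*
- *$\|u\|<\rho$;*
- *$u$ is supported in the $\rho$-neighbourhood of the set where $g^*\xi_0\ne\xi_0$.*

The proof occupies 3.A–3.D. For small $\delta$, the structure $\xi'=g^*\xi_0$ is tight and induces the usual orientation. We make it equal to $\xi_0$ near $K$ by pulling it back in six rounds. The only real obstruction is the twisting of dividing curves along the tubes. Solid tori measure sums of such twists, and three solid tori suffice to isolate a single one.

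### A  The test tori

Apply Lemma 2.6 with $B$ the closed 1-neighbourhood of $K$ and $\eta<\min(\rho,1)/20$. We work only with the finitely many pieces contained in $B$. A piece is skipped if the pieces it requires from earlier rounds have not been treated. Each requirement concerns adjacent pieces, so none of those meeting $K$ is skipped.

Let $Y_0$ be a tube, joining nodes $W$ and $W'$. The union $W\cup Y_0\cup W'$ is a ball. In a neighbourhood of this ball that meets no other node, draw two disjoint auxiliary tubes $Y_1,Y_2$. They join the two remaining discs of $W$ to the two remaining discs of $W'$. We require that they meet the ball only along these discs and agree with $H$ near them. They may cross the other tubes of $H$.

Let $A_i$ be the lateral annulus of $Y_i$. For $\{i,j,k\}=\{0,1,2\}$, let $T_k$ be the smooth solid torus formed by
$$W\cup W'\cup Y_i\cup Y_j$$
together with two half-balls in the ends of $Y_k$. Its boundary consists of the two pairs of pants, the annuli $A_i$ and $A_j$, and two caps.

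Choose the auxiliary annuli and the caps $\xi_0$-convex. By Lemma 2.4, the dividing set of $\partial T_k$ consists of two strands running once around $T_k$. A dividing set separates, so the strands close up into two curves. Hence $T_k$ is standard. Choose its collar so thin that $T_k^1$ meets no other node.

Next choose disjoint open neighbourhoods $O_P$ of the pants $P$, each of diameter less than $2\eta$. We take them so thin that, for every test torus $T_k$, each $O_P$ either lies in its collar or is disjoint from $T_k^1$. Around the three boundary circles $m$ of $P$, choose disjoint model tubes $N_m=\{x^2+y^2\le c\}$ inside $O_P$. They are standard, with $t(N_m)=-1$.

Finally choose $\delta$ so that Lemma 2.3 applies to all the $T_k$ and $N_m$. None of these choices depends on $g$.

### B  First round: the pants

Since $t(g(N_m))=-1$, the tube $N_m$ has a $\xi'$-Legendrian core with the same contact framing as $m$. By the Legendrian neighbourhood theorem and isotopy extension, a diffeomorphism supported in $N_m$ makes $\xi'$ equal to $\xi_0$ near $m$.

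A small perturbation in $O_P$ now makes $P$ convex for $\xi'$. By Lemma 2.4, each of the two dividing sets consists of three arcs joining the three boundary circles in pairs. Any two such systems in a pair of pants are isotopic if their endpoints may move. Relative to the boundary, they therefore differ by some number of half-twists near each circle.

These half-twists are induced by the ambient diffeomorphisms
$$(\theta,x,y)\longmapsto\big(\theta+\pi\,b(x^2+y^2),\,x,\,y\big),$$
where $b$ is a cutoff function equal to 1 near 0. Such a map preserves $P$, and it preserves the plane field $\xi_0$ near $m$. After pulling back by suitable powers of these maps, Lemma 2.5 applies to $P$.

We obtain a diffeomorphism $u_1$, supported in the sets $O_P$, such that $\xi_1=u_1^*\xi'$ equals $\xi_0$ near the pants. By the choice of the $O_P$, the map $u_1$ preserves every $T_k^{\pm1}$. Lemma 2.3 therefore gives
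$$t_{\xi_1}(X)=t(g\circ u_1(X))=t_{\xi_0}(T_k)\tag{$**$}$$
for every solid torus $X$ with $T_k^{-1}\subset\operatorname{Int}X\subset T_k^1$.

### C  Second round: the annuli

Fix a tube $Y_0$ and its three test tori. Perturb the annuli $A_0,A_1,A_2$ and the caps slightly, away from their boundaries, so that they are $\xi_1$-convex. We identify the perturbed surfaces with the original ones.

By Lemma 2.4, both dividing sets on $A_i$ consist of two arcs crossing the annulus, and they have the same endpoints. Let $n_i\in\frac12\mathbf Z$ be the number of right-handed turns around $Y_i$ that the arcs of $\xi_1$ make relative to those of $\xi_0$. This number does not depend on a direction along the tube.

On the pants the two dividing sets coincide, and on the caps they are isotopic. So the perturbed $T_k$ is standard for $\xi_1$, and the linking number of its dividing curves has changed by $n_i+n_j$. Lemma 2.2 and ($**$) show that this change is zero. Thus
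$$n_0+n_1=0,\qquad n_0+n_2=0,\qquad n_1+n_2=0,$$
and so $n_0=0$.

We now forget the auxiliary tubes. Undo the perturbation of $A_0$ by an ambient isotopy and apply Lemma 2.5. This makes the structure equal to $\xi_0$ near $A_0$, by a diffeomorphism supported near $A_0$ and away from the pants. For different tubes the supports can be taken disjoint.

### D  Last rounds: discs and balls

In the third round we perturb the structure to make each disc $\Delta$ convex. Its dividing set is a single arc, so Lemma 2.5 makes the structure equal to $\xi_0$ near $\Delta$. The support can be kept away from $\partial H$.

The two structures now agree near the boundary of each node and each tube. In the fourth round, (C2) makes them agree inside these balls, hence near the treated part of $H$.

In the fifth round we treat the discs $D$ in the same way as the discs $\Delta$, with supports disjoint from $H_0$. The structures then agree near the treated part of $H_0\cup\bigcup D$. In the sixth round, (C2) makes them agree in the cells, and therefore near $K$.

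Each round is a product of diffeomorphisms supported in disjoint sets of diameter less than $2\eta$. When the current structure already equals $\xi_0$ on one of these sets, we do nothing there. So one round moves points by less than $2\eta$, and it enlarges the set of disagreement by less than $2\eta$. Since $12\eta<\rho$, the composite $u$ of the six rounds has the required properties. This proves Proposition 3.1. □

### E  Extension lemma

**Lemma 3.2.** *In $\mathbf R^3$, let $K$ be compact and $Z$ closed. Let $U\supset K$ and $O\supset K\cap Z$ be open. For every $\varepsilon>0$ there is $\delta>0$ with the following property. If a contact immersion $\phi\colon U\to\mathbf R^3$ is $\delta$-close to the inclusion and is the identity on $U\cap O$, then there is a contactomorphism $\psi$ with compact support in $U$ such that*
$$\|\psi\|<\varepsilon,\qquad\psi=\phi\text{ on }K,\qquad\psi=\operatorname{id}\text{ on }Z.$$

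*Proof.* Add to $Z$ the complement of a relatively compact open neighbourhood of $K$ in $U$. Write $K_r$ and $Z_r$ for closed $r$-neighbourhoods. Choose $\rho<\varepsilon/2$ with $K_{3\rho}\subset U$ and $K_{3\rho}\cap Z_{3\rho}\subset O$.

The map $f$ equal to $\phi$ on $K_{3\rho}$ and to the identity on $Z_{3\rho}$ is well defined. For small $\delta$, by (T3), it is an embedding near $K_{2\rho}\cup Z_{2\rho}$. Apply (T2) to the part of this set inside a large ball, and use the identity outside the ball. Then apply (T1). We obtain a diffeomorphism $g$ of $\mathbf R^3$ equal to $f$ on $K_\rho\cup Z_\rho$, and $\|g\|$ is as small as we wish when $\delta$ is small.

Apply Proposition 3.1 to $h=\operatorname{id}$ and to the closure of $\mathbf R^3\setminus Z$. The map $g$ is contact on $K_\rho\cup Z_\rho$, so $u$ is the identity on $K\cup Z$. Take $\psi=g\circ u$. □

## 4 Proofs of the theorems

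### A  Approximation

*Proof of Theorem 1.3.* Clearly a) implies b).

**b) ⇒ c).** Orientation is preserved by (T3). Let contact embeddings $\phi_n$ converge to $h$ on a ball $\Omega$. Let $L$ be a Legendrian core of an open solid torus $U\subset\Omega$. Choose concentric tubes $A\subset B$ around $L$ in $U$, and a tube $X$ around a core of $h(U)$, such that
$$h(A)\subset\operatorname{Int}X,\qquad X\subset h(\operatorname{Int}B).$$
For large $n$ we have $\phi_n(A)\subset\operatorname{Int}X\subset\phi_n(B)$. By Lemma 2.1, $\phi_n(L)$ is a core of $X$, hence of $h(U)$. It has the same Thurston–Bennequin number as $L$, so $t(h(U))\ge t(U)$. The same argument for $h^{-1}$ gives equality, after shrinking $\Omega$.

**c) ⇒ b).** In suitable Darboux balls, $h$ satisfies the hypotheses of Proposition 3.1. Approximate it by smooth embeddings $g$, using (T1), and let $\rho$ and $\delta$ tend to 0. The contact embeddings $g\circ u$ converge uniformly to $h$ on any given compact ball.

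**b) ⇒ a).** Call a closed set $C\subset V$ *good* if it has an open neighbourhood $U$ on which contact immersions approximate $h$ within any continuous positive function on $V$. The empty set is good.

Let $(K_i)$ be a locally finite family of disjoint compact sets. Assume each lies in a Darboux ball $O_i$ on which $h$ is a uniform limit of contact embeddings. We claim that $C\cup\bigcup K_i$ is good whenever $C$ is.

Choose a closed neighbourhood $C'\subset U$ of $C$, and a locally finite family of disjoint compact neighbourhoods $L_i\subset O_i$ of the $K_i$. Choose also a locally finite family of open sets $U_i\supset C'\cap L_i$, with $U_i$ relatively compact in $U\cap O_i$.

Let $\phi\colon U\to V'$ be a contact immersion and $\phi_i\colon O_i\to V'$ contact embeddings, all approximating $h$. If the approximations are good enough, $\phi_i^{-1}\circ\phi$ is defined on $U_i$ and is as close to the inclusion as we wish. Lemma 3.2 extends its restriction to $C'\cap L_i$ to a small contactomorphism $\psi_i$ of $O_i$.

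The maps $\phi$ on $\operatorname{Int}C'$ and $\phi_i\circ\psi_i$ on $\operatorname{Int}L_i$ agree on overlaps. They define a contact immersion close to $h$, on a neighbourhood that does not depend on the prescribed error. The conditions imposed on $\phi$ form a locally finite family, so they can all be met. This proves the claim.

The handles of a sufficiently fine triangulation, sorted by index, cover $V$ by four such families. Hence $V$ is good. By (T3), a contact immersion $V\to V'$ close enough to $h$ in this sense is bijective. □

### B  Smoothing

*Proof of Theorem 1.4.* Uniqueness follows from Theorem 1.3. For existence, cover the manifold by countably many charts. It is enough to show that a compatible smooth contact structure on an open set $Y$ extends to $Y\cup W$, for any chart domain $W$.

Regard $W$ as an open subset of $\mathbf R^3$, and put $O=Y\cap W$. This set has two smooth contact structures, written $O_W$ and $O_Y$, and the identity between them is a contact homeomorphism. All distances below are Euclidean.

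Exhaust $O$ by compact sets $K_j\subset\operatorname{Int}K_{j+1}$. Choose compact neighbourhoods $M_j$ of their frontiers, and a locally finite family of relatively compact open sets $U_j\supset M_j$ in $O$. Let $\delta_j$ be given by Lemma 3.2 for $M_j\subset U_j$, with $Z=\varnothing$ and error $1/j$. Choose a continuous function $\varepsilon\colon O\to(0,1)$ such that
$$\varepsilon(p)<\tfrac12\,d(p,\mathbf R^3\setminus O),\qquad 2\varepsilon<\delta_j\text{ on }U_j,\qquad\varepsilon<1/j\text{ off }K_j.$$
For a self-map $\theta$ of $O$, let $\hat\theta$ denote its extension by the identity to $\mathbf R^3$.

**Assertion.** *If a contactomorphism $\theta$ of $O_W$ is $2\varepsilon$-close to the identity, then $\hat\theta$ is a uniform limit of contactomorphisms of $\mathbf R^3$.*

*Proof.* Lemma 3.2 gives a contactomorphism $\psi_j$ with $\|\psi_j\|<1/j$ that equals $\theta$ on $M_j$. The map equal to $\theta$ on $K_j$ and to $\psi_j$ elsewhere is a contact immersion of $\mathbf R^3$, and it is the identity outside a compact set. It is therefore a contactomorphism. It lies within $3/j$ of $\hat\theta$. □

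By Theorem 1.3 there is a contactomorphism $k\colon O_W\to O_Y$ that is $\varepsilon$-close to the identity. There are also contactomorphisms $l_n\colon O_Y\to O_W$ with
$$|l_n(k(p))-k(p)|<\varepsilon(p)/n.$$
The Assertion applies to each $l_n\circ k$. Hence $\hat k$ is a uniform limit of contactomorphisms of $\mathbf R^3$. It is a continuous bijection, so it is a contact homeomorphism, and it preserves $W$.

Reparametrizing $W$ by $\hat k$ gives a new chart of the topological contact atlas. Its transition map to $Y$ is the smooth contactomorphism $k$. This chart extends the smooth structure to $Y\cup W$. □

### C  Families

*Proof of Theorem 1.5.* Families are continuous for the $C^\infty$ topology, and families of contactomorphisms have supports in a common compact set. Consider the following two statements.

**$P(k)$.** Let $B\subset O$ be a compact set and an open set in a contact manifold, and let $\varepsilon>0$. There is $\delta>0$ such that every $\mathbf S^k$-family of contactomorphisms, supported in $B$ and of norm less than $\delta$, extends to a $\mathbf D^{k+1}$-family supported in $O$ and of norm less than $\varepsilon$.

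**$Q(k)$.** Lemma 3.2 holds for $\mathbf S^k$-families of contact embeddings, and produces a family $\psi$.

We prove both by induction on $k$. The statement $Q(0)$ is Lemma 3.2.

*The statements $P(0),\dots,P(k-1)$ imply $Q(k)$.* Enlarge $Z$ as in the proof of Lemma 3.2. Choose compact sets $K_0,\dots,K_k=K$ in $U$ and closed sets $Z_0,\dots,Z_k=Z$, each a neighbourhood of the next, with $K_0\cap Z_0\subset O$. Choose numbers $\varepsilon_0\ll\dots\ll\varepsilon_k=\varepsilon$, starting from the last. For a parameter $a\in\mathbf S^k$, let $E_j(a)$ be the set of contactomorphisms of norm less than $\varepsilon_j$ that equal $\phi_a$ on $K_j$ and the identity on $Z_j$.

For small $\delta$, Lemma 3.2 shows that each $E_0(a)$ is nonempty. Moreover $E_0$ has continuous local sections. Indeed, for $a'$ near $a$, the embedding $\phi_{a'}\circ\phi_a^{-1}$ is $C^\infty$-close to the inclusion. Its Legendrian graph is then the 1-jet of a small function [Ly], which vanishes on any open set where the embedding is the identity. Cut this function off inside a fixed neighbourhood of $K_0$ that meets $Z_0$ only in $O$. Composing the resulting contactomorphism with a fixed element of $E_0(a)$ gives the local section.

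Triangulate $\mathbf S^k$ so that $E_0$ has a section over every closed simplex. We construct $\psi_a\in E_j(a)$ over the $j$-skeleton by induction on $j$. Let $\sigma$ be a $(j+1)$-simplex, with section $\chi_a$. On $\partial\sigma$, the family $\chi_a^{-1}\psi_a$ has norm less than $2\varepsilon_j$ and is the identity on $K_j\cup Z_j$. By $P(j)$ it extends over $\sigma$ to a family $\theta_a$ of norm less than $\varepsilon_{j+1}/2$, supported off $K_{j+1}\cup Z_{j+1}$. Set $\psi_a=\chi_a\theta_a$.

*The statement $Q(k)$ implies $P(k)$.* Cover a neighbourhood $B'$ of $B$ by compact sets $K_1,\dots,K_N$. Choose them so that each $K_i$ lies in a Darboux ball $O_i\subset O$ of diameter less than $\varepsilon/2$. Let $Z_i$ be the union of $K_1,\dots,K_i$ and the complement of $\operatorname{Int}B'$.

The given family $\phi^0=\phi$ is the identity on a fixed neighbourhood of $Z_0$. Suppose that $\phi^{i-1}$ is small and is the identity on a fixed neighbourhood of $Z_{i-1}$. By $Q(k)$ in $O_i$, there is a small family $\psi^i$ supported in $O_i$ with two properties. It equals $\phi^{i-1}$ on a fixed neighbourhood of $K_i$, and it is the identity on a smaller fixed neighbourhood of $Z_{i-1}$. Then $\phi^i=(\psi^i)^{-1}\phi^{i-1}$ is small and is the identity on a fixed neighbourhood of $Z_i$.

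Since $Z_N$ is the whole manifold, $\phi=\psi^1\cdots\psi^N$. For small $\delta$, the norms of the factors add up to less than $\varepsilon/2$. By (C6), we can contract the factors one at a time, each within its own ball $O_i$. The norm of the product stays below $\varepsilon$ throughout. This proves $P(k)$, and with it part a).

For part b), note that the uniform distance on $\overline G$ is right invariant. So, by a), spheres of small diameter in $G$ bound balls of small diameter, uniformly in each dimension. Let $(X,A)$ be a compact polyhedral pair. Induction over the skeleta of a fine triangulation gives two facts.

- Let $f\colon X\to\overline G$ be continuous, and suppose that $f|_A$ is a continuous map to $G$. Then $f$ is a uniform limit of continuous maps $f_n\colon X\to G$ equal to $f$ on $A$. At the vertices we use the density of $G$ given by Theorem 1.3.
- Two sufficiently close maps $X\to G$ that agree on $A$ are homotopic in $G$ relative to $A$, by a homotopy with small tracks.

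Concatenate such homotopies from $f_n$ to $f_{n+1}$ for all large $n$. Their tracks tend to zero, so the result extends to a homotopy in $\overline G$, relative to $A$, from some $f_n$ to $f$. Taking $(X,A)=(\mathbf D^k,\mathbf S^{k-1})$ for all $k$ shows that $G\to\overline G$ is a weak homotopy equivalence. □
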